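\documentclass[a4paper,10pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{claimproof}{\par\noindent\textit{Proof of the claim:}\space}{\hfill$\blacksquare$\par\medskip}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sub}{\mathbf{Sub}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
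\newcommand{\m}{\mathfrak{m}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Palg}{\mathcal{P}^{\mathrm{alg}}}
\newcommand{\ST}{\mathcal{S}_T}
\newcommand{\Salg}{\mathcal{S}_T^{\mathrm{alg}}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\BC}{B\text{-}C}
\newcommand{\CB}{C\text{-}B}
\newcommand{\CBC}{C\text{-}BC}

\begin{document}
\title{Chabauty limits of algebraic groups acting on trees and buildings\\ \large The general case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the simple algebraic groups over local fields with a given Bruhat--Tits tree $T$ form a closed subset of the space of simple boundary-$2$-transitive groups of $T$. This was conjectured by Stulemeijer, who treated quasi-split groups and the groups $\SL_2(D)$. We prove the corresponding statement in every rank, with no restriction on the characteristic, and we determine the topology of the resulting space. The absolute type of a group can change in the limit, but only in residue characteristic $2$ or $3$, and in five families that we list. As an application, a Bruhat--Tits building of dimension at least $3$ is determined by its balls of some finite radius if and only if its ground field has characteristic $0$.
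\end{abstract}

\tableofcontents

\section{Introduction}
\begin{flushright}
\begin{minipage}[t]{0.45\linewidth}\itshape\small
Je plie, et ne romps pas.\\
\upshape (La Fontaine, \emph{Le Ch\^ene et le Roseau}, 1668)
\end{minipage}
\end{flushright}

A Bruhat--Tits tree is determined by two integers, so it retains almost nothing of the local field it comes from. A single tree $T$ can therefore carry infinitely many algebraic groups, and these must accumulate in the compact Chabauty space $\Sub(\Aut(T))$. Caprace and Radu \cite{CR} suggested looking for new simple groups among such limits. Stulemeijer \cite{Stu} conjectured that \emph{every limit of algebraic groups is algebraic}. We prove this conjecture and its analogue for buildings of any dimension.

Throughout, an \emph{algebraic group} is an absolutely almost simple, simply connected, isotropic group $G$ over a non-archimedean local field $K$. We write $X_G$ for its Bruhat--Tits building, and $\hat G$ for the image of $G(K)$ in $\Aut(X_G)$, which is $G(K)$ modulo its centre. Let $T$ be a locally finite thick semiregular tree (no other tree is of the form $X_G$). Let $\ST$ be the set of isomorphism classes of topologically simple closed subgroups of $\Aut(T)$ that are $2$-transitive on $\partial T$. With the quotient of the Chabauty topology, it is a compact Hausdorff space \cite[Theorem~1.2]{CR}. Let $\Salg\subset\ST$ consist of the classes of the groups $\hat G$ with $X_G\cong T$.

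\begin{theorem}\label{Thm:main}
For every $T$, the set $\Salg$ is closed in $\ST$.
\end{theorem}

It is proved in \cite{Stu} that the quasi-split groups form a closed subset of $\ST$, and so do the groups $\SL_2(D)$ with $D$ a division algebra. This gives Theorem~\ref{Thm:main} for the $(p^n+1)$-regular trees with $3\nmid n$ and for the trees of bidegree $(p^{3n}+1,p^n+1)$. We know of no earlier proof for any other Bruhat--Tits tree.

We also obtain the homeomorphism type of $\Salg$. Let $\hat\N$ be the one-point compactification of $\N$.

\begin{theorem}\label{Thm:explicit trees}
Let $T$ have bidegree $(p^m+1,p^n+1)$, with $p$ prime and $m\ge n\ge1$. Then $\Salg$ is homeomorphic to
\begin{enumerate}
\item $\hat\N\times\{1,\dots,k\}$ if $p$ is odd and $m=n$, where $k=\lfloor n/2\rfloor+3$ if $3\mid n$ and $k=\lfloor n/2\rfloor+2$ otherwise;
\item $\hat\N\times\{1,2\}$ if $p$ is odd and $m/n\in\{2,\frac32\}$;
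\item $\hat\N^2$ if $p=2$ and $m/n\in\{1,2,\frac32\}$;
\item $\hat\N$ if $m/n\in\{3,4,\frac43\}$.
\end{enumerate}
The isolated points of $\Salg$ are the groups over fields of characteristic $0$. For all other trees, $\Salg$ is empty.
\end{theorem}

In higher rank the building varies with the group. We therefore work in the space $\PP$ of pairs $(X,H)$, where $X$ is a locally finite affine building and $H$ is a closed chamber-transitive group of automorphisms. Two pairs are close if they agree on large balls (Definition~\ref{Def:actions}). Let $\Palg\subset\PP$ be the set of all pairs $(X_G,\hat G)$. The \emph{valency} of a pair is the number of chambers adjacent to a given chamber.

\begin{theorem}\label{Thm:all ranks}
For every $N$, the elements of $\Palg$ of valency at most $N$ form a compact set. In particular, $\Palg$ is closed in $\PP$.
\end{theorem}

Thus no exotic affine building is a limit of Bruhat--Tits buildings. To describe $\Palg$, recall that an algebraic group is determined by its local index $\Lambda=(\Delta,\theta)$ and by a separable totally ramified extension $L/K$ of degree $e=e(\Delta)\le3$ (see Section~\ref{Sec:groups}). We denote it by $G_{\Lambda,K,L}$. Here $\Delta$ is an affine Dynkin diagram and $\theta$ is an automorphism of $\Delta$. There are five families with $e>1$. In the following table, $\Delta^u$ is the diagram with $e=1$ that has the same Coxeter graph as $\Delta$, and we use the conventions $D_3=A_3$ and $C_1=A_1$.
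\begin{equation}\label{Tab:ramified}
\begin{array}{c|ccccc}
\text{absolute type}&A_{2n-1}\ (n\ge3)&D_{n+1}\ (n\ge2)&A_{2n}\ (n\ge1)&E_6&D_4\\ \hline
e&2&2&2&2&3\\
\Delta&\BC_n&\CB_n&\CBC_n&F_4^{\mathrm I}&G_2^{\mathrm I}\\
\Delta^u&B_n&C_n&C_n&F_4&G_2
\end{array}
\end{equation}
Let $\LL_{q,e}$ be the space of pairs $(K,L)$, where $K$ has residue field $\F_q$ and $L/K$ is totally ramified of degree $e$, \emph{possibly inseparable} (Definition~\ref{Def:pairs}). It contains one inseparable pair if $e$ is the residue characteristic $p$, and none otherwise. For that pair we set
\begin{equation}\label{Eq:inseparable}
G_{\Lambda,K,L}=G_{\Lambda^u,K,K},\qquad\text{where }\Lambda^u=(\Delta^u,\theta).
\end{equation}

\begin{theorem}\label{Thm:explicit all ranks}
The map
\[
\Psi\colon\bigsqcup_{\Lambda,q}\LL_{q,e(\Delta)}\to\Palg,\qquad (K,L)\mapsto (X_G,\hat G)\ \text{ with } G=G_{\Lambda,K,L},
\]
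is continuous, closed and surjective, and it makes no identifications other than those resulting from \eqref{Eq:inseparable}. The space $\Palg$ is countable, and its isolated points are the groups in characteristic $0$. Its second Cantor--Bendixson derivative is discrete. It consists of the groups of absolute type $A_1$, $B_n$, $C_n$ or $F_4$ in characteristic $2$, and of those of type $G_2$ in characteristic $3$.
\end{theorem}

For example, in residue characteristic $2$, ramified groups $\SU_4$ of Witt index $1$ converge to the non-split form of $\Sp_4$ as the different of $L/K$ grows. In residue characteristic $3$, trialitarian groups converge to $G_2$. The case $\Delta=\CBC_1$ is the convergence of $\SU_3$ to $\SL_2$ discovered in \cite{Stu}.

Call a building $X$ \emph{locally rigid} if there is $R$ with the following property: a simply connected simplicial complex is isomorphic to $X$ as soon as each of its balls of radius $R$ is isomorphic to a ball of radius $R$ in $X$. Balls are here the pointed full subcomplexes defined by the graph metric.

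\begin{corollary}\label{Cor:rigidity}
Let $G$ be an algebraic group over $K$. If $K$ has positive characteristic and $\dim X_G\ge2$, then $X_G$ is not locally rigid. If $K$ has characteristic $0$ and $\dim X_G\ge3$, then $X_G$ is locally rigid.
\end{corollary}

In type $\tilde A_n$, this is the simplicial form of a theorem of de la Salle and Tessera \cite{dlST}, and we deduce the corollary from Theorems~\ref{Thm:all ranks} and~\ref{Thm:explicit all ranks} by their strategy. As in their paper, dimension $2$ in characteristic $0$ is left open.

The plan of treating quasi-split groups of all ranks first, and then descending, was proposed in \cite{Stu}. We carry it out without integral models, as follows.
\begin{enumerate}
\item Given a sequence of groups $G_i$, we consider the group $G^\flat$ of bounded elements in their ultraproduct. Any homomorphism $G^\flat\to G_\infty(K_\infty)$ that respects Bruhat cells forces $G_i$ to converge to $G_\infty$ (Proposition~\ref{Prop:criterion}). Surjectivity need not be checked, since a counting argument replaces it.
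\item The fields $K_i\subset L_i$ have a limit $K_\infty\subset L_\infty$, which may be inseparable (Section~\ref{Sec:arithmetic}).
\item For $\theta=\id$, we obtain the homomorphism by taking limits of matrix entries. If $L_\infty/K_\infty$ is inseparable, the image is either a symplectic group or a group of mixed type, and a very special isogeny takes the latter to a split group (Section~\ref{Sec:split}).
\item For general $\theta$, the Galois descent data converge as well (Section~\ref{Sec:descent}).
\item The theorems then follow from the compactness of $\LL_{q,e}$ and the rigidity theorem of Borel and Tits (Section~\ref{Sec:proofs}).
\end{enumerate}
The price of using an ultrafilter is that, unlike \cite{Stu}, we get no explicit rate of convergence.

The comparison of close local fields goes back to Krasner and Deligne \cite{Del}. Ganapathy \cite{Gan} proved congruences between parahoric group schemes over close fields for arbitrary reductive groups, and families of unramified groups are studied in \cite{BI}. Ganapathy's theorem is close to the separable case of our continuity statement. However, the closeness it requires depends on the ramification of the group, so it does not cover the inseparable limits. The groups that we meet in those limits are familiar from another degeneration: they occur in the fibres in characteristic $e$ of the group schemes over $\Z[t^{\pm1}]$ constructed by Tits and studied by Louren\c co \cite{Lou}.

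\section{The algebraic groups under consideration}\label{Sec:groups}

For a local field $K$, we write $v_K$ for the valuation with value group $\Z$, $\OO_K$ for the ring of integers and $\m_K$ for its maximal ideal. The residue field has order $q$ and characteristic $p$.

\subsection{Local indices}

Let $G$ be an algebraic group over $K$. The absolute Galois group acts on the absolute Dynkin diagram of $G$ by the $*$-action. Let $e\in\{1,2,3\}$ be the largest size of an orbit of the inertia group. If $e=1$, put $L=K$. Otherwise, let $L$ be the field of definition of a vertex in such an orbit. It is a separable totally ramified extension of degree $e$.

Let $\Delta$ be the local Dynkin diagram of $G$ over the maximal unramified extension of $K$. Giving $\Delta$ is the same as giving the absolute type and $e$. If $e=1$, it is the extended Dynkin diagram, which we name after the absolute type. The other diagrams are listed in \eqref{Tab:ramified}. The automorphisms of $\Delta$ are those of its Coxeter graph, except that $\Aut(\CBC_n)$ is trivial. The Frobenius acts on $\Delta$ by an automorphism $\theta$.

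By a \emph{local index} we mean a pair $\Lambda=(\Delta,\theta)$, where $\theta\in\Aut(\Delta)$ has at least two orbits of vertices and is taken up to conjugacy. We use the classification of Kneser and Bruhat--Tits in the following form; see \cite[\S4]{Tit79}, \cite{BT87} or \cite[Chapter~10]{KP}.

\begin{theorem}\label{Thm:classification}
Fix $K$. The map $G\mapsto(\Lambda,L)$ is a bijection from the isomorphism classes of algebraic groups over $K$ onto the pairs consisting of a local index and a $K$-isomorphism class of separable totally ramified extensions of degree $e(\Delta)$. The relative rank of $G$ is one less than the number of orbits of $\theta$. If $K'/K$ is unramified of degree $k$, then $G_{K'}$ has the invariants $((\Delta,\theta^k),LK')$.
\end{theorem}

We say that $G$ is \emph{residually split} if $\theta=\id$. Such a group is quasi-split.

\subsection{Groups of relative rank \texorpdfstring{$1$}{1}}

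The local indices with two orbits, and the degrees of the corresponding trees, are as follows \cite[4.2 and 4.3]{Tit79}. The degrees can also be read off from Proposition~\ref{Prop:descent facts}.
\begin{equation}\label{Tab:rank one}
\begin{array}{l|l|l}
\Delta&\theta&\text{bidegree}\\ \hline
A_{2d-1}\ (d\ge1)&\text{rotation by }2r,\ r\in(\Z/d\Z)^\times/\pm1&(q^d+1,q^d+1)\\
\CBC_1&\id&(q+1,q+1)\\
A_2&\text{reflection}&(q^3+1,q+1)\\ \hline
A_3&\text{reflection without fixed vertex}&(q^3+1,q^3+1)\\
C_2,\ \CB_2&\text{non-trivial}&(q^2+1,q+1)\\
C_3,\ \CB_3&\text{non-trivial}&(q^3+1,q^2+1)\\
D_4&\text{of order }4&(q^4+1,q+1)\\
D_5&\text{of order }4&(q^4+1,q^3+1)
\end{array}
\end{equation}
The first three lines are the groups $\SL_2(D)$ and $\SU_3$ treated in \cite{Stu}.

\section{The Bruhat--Tits building of a group}

\subsection{Bruhat cells}

Let $G$ be an algebraic group over $K$. We recall some standard facts \cite{BT72,BT84,Tit79}. The building $X_G$ has an irreducible affine Coxeter system $(W,S)$ and a $W$-valued distance $\delta$ on chambers. A panel of type $s\in S$ lies in $q_s+1$ chambers. If $s_1\cdots s_n$ is a reduced word, there are $q_{s_1}\cdots q_{s_n}$ chambers at distance $s_1\cdots s_n$ from a given one.

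The action of $G(K)$ is proper and type-preserving. It is also \emph{Weyl-transitive}, that is, transitive on the pairs of chambers at any given distance $w\in W$. Fix a chamber $c$ with stabiliser $B$, and put $w(g)=\delta(c,gc)$. The fibres of the map $w\colon G(K)\to W$ are the double cosets of $B$, and $BsB\cdot BwB=BswB$ whenever $\ell(sw)>\ell(w)$.

The next statement summarises unramified descent; see \cite[\S5]{BT84}, \cite[1.10 and 1.11]{Tit79} and \cite[Lemma~1.6 and Proposition~1.11]{Ric}.

\begin{proposition}\label{Prop:descent facts}
Let $K'/K$ be a finite unramified extension such that $G'=G_{K'}$ is residually split. The Frobenius stabilises a chamber of $X_{G'}$. Let $B'$ be the stabiliser of any such chamber, and let $w'\colon G(K')\to W'$ be the corresponding map. The Coxeter graph of $(W',S')$ is that of $\Delta$, and the Frobenius acts on it by $\theta$. Moreover:
\begin{enumerate}
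\item $B'\cap G(K)$ is the stabiliser of a chamber of $X_G$, we have $W=(W')^\theta$, and $w$ is the restriction of $w'$;
\item $S$ consists of the longest elements $w_J$ of the subgroups $\langle J\rangle$, where $J$ runs over the $\theta$-orbits in $S'$, and $q_{w_J}=q^{\ell'(w_J)}$, where $\ell'$ is the length in $W'$.
\end{enumerate}
\end{proposition}

In particular, $(W,S)$ and the numbers $q_s$ depend only on $\theta$, on $q$ and on the Coxeter graph of $\Delta$.

The following lemma is a variant of the classical Mautner argument.

\begin{lemma}\label{Lem:Weyl-transitive}
A closed Weyl-transitive subgroup $H$ of $G(K)$ is equal to $G(K)$.
\end{lemma}
\begin{proof}
Fix a maximal split torus, with centraliser $M$ and apartment $A$. The pointwise fixator of $A$ is the maximal compact subgroup $M_0$ of $M(K)$.

We first show that every coset $gM_0$ meets $H$. Let $x_n,y_n$ be chambers of $A$ going to infinity in two opposite regular directions. Each chamber of $A$ lies on a minimal gallery from $x_n$ to $y_n$ for all large $n$. Choose $h_n\in H$ agreeing with $g$ on $x_n$ and $y_n$. A minimal gallery is determined by its type and its extremities, so $h_n$ agrees with $g$ on all these galleries. By properness, $(h_n)$ has an accumulation point in $H$, and this point lies in $gM_0$.

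Now let $U$ be the unipotent radical of a minimal parabolic subgroup containing $M$, and let $u\in U(K)$. Choose $z$ in the split torus such that conjugation by $z$ contracts $U(K)$. By the above, $H$ contains $a=zm_1$ and $um_2$ for some $m_1,m_2\in M_0$. As $M_0$ is compact, $m_1^{n}\to1$ along a sequence of integers $n\to\infty$. Since $z$ centralises $M(K)$, along that sequence we have
\[
a^n(um_2)a^{-n}=m_1^n(z^nuz^{-n})m_2m_1^{-n}\longrightarrow m_2.
\]
Hence $m_2\in H$, and so $u\in H$. Thus $H$ contains $U(K)$, and likewise the opposite group. These two groups generate $G(K)$, by the solution of the Kneser--Tits problem over local fields \cite{PR}.
\end{proof}

\subsection{The space of actions}

\begin{definition}\label{Def:actions}
Let $\PP$ be the set of isomorphism classes of pairs $(X,H)$, where $X$ is a locally finite thick irreducible affine building and $H\le\Aut(X)$ is closed, type-preserving and chamber-transitive. Isomorphisms are not required to preserve types.

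For a chamber $c$, let $X(c,r)$ be the union of the closed chambers at gallery distance at most $r$ from $c$. Let $H[r]$ be the set of maps $X(c,r)\to X(c,2r)$ induced by the elements of $H$ that move $c$ by at most $r$. For $r\ge1$, we say that $(X,H)$ and $(X',H')$ are \emph{$r$-close} if some isomorphism $X(c,2r)\to X'(c',2r)$ takes $c$ to $c'$ and $H[r]$ onto $H'[r]$. Any two pairs are declared $0$-close. The distance between two pairs is the infimum of the numbers $2^{-r}$ such that they are $r$-close.
\end{definition}

By chamber-transitivity, the choice of $c$ and $c'$ does not matter. Being $r$-close is an equivalence relation, and it becomes finer as $r$ grows. If two pairs are $r$-close for all $r$, K\H onig's lemma gives an isomorphism $X\to X'$ taking $H[r]$ onto $H'[r]$ for all $r$. It conjugates $H$ to $H'$, because both groups are closed. So $\PP$ is an ultrametric space. The valency is a locally constant function on it.

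\subsection{A criterion for convergence}

From now on, $\U$ is a non-principal ultrafilter on $\N$. The words ``almost all'' and the symbol $\lim$ refer to $\U$. Any datum with finitely many possible values is the same for almost all $i$.

For $i\in\N\cup\{\infty\}$, let $G_i$ be an algebraic group over $K_i$, with building $X_i$ and base chamber $c_i$. Assume that all the $X_i$ have the same $(W,S)$ and the same numbers $q_s$. Let $G^\flat$ be the subgroup of the ultraproduct $\prod_\U G_i(K_i)$ consisting of the elements $g=(g_i)$ that move $c_i$ by a bounded distance. For such $g$, the element $w(g_i)\in W$ is the same for almost all $i$, and we denote it by $w(g)$.

\begin{definition}
A \emph{reduction} is a homomorphism $\rho\colon G^\flat\to G_\infty(K_\infty)$ such that $w(\rho(g))=w(g)$ for all $g\in G^\flat$.
\end{definition}

\begin{proposition}\label{Prop:criterion}
If $\rho$ is a reduction, then its image is dense in $G_\infty(K_\infty)$, and $\lim\,(X_i,\hat G_i)=(X_\infty,\hat G_\infty)$ in $\PP$.
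\end{proposition}
\begin{proof}
In the ultraproduct of the chamber sets of the $X_i$, let $Y$ be the set of elements at bounded distance from $c=(c_i)$. It inherits a $W$-valued distance $\delta$ and a Weyl-transitive action of $G^\flat$, and $\delta(gc,hc)=w(g^{-1}h)$. Since $\rho$ preserves $w$, the formula $f(gc)=\rho(g)c_\infty$ defines an equivariant map from $Y$ to the set of chambers of $X_\infty$. This map preserves $\delta$, so it is injective.

For each $w\in W$, the number of chambers at distance $w$ from $c_i$ is finite and independent of $i\in\N\cup\{\infty\}$. It is therefore also the number of elements of $Y$ at distance $w$ from $c$. Hence $f$ is bijective. It follows that $\rho(G^\flat)$ is Weyl-transitive on $X_\infty$, and so it is dense by Lemma~\ref{Lem:Weyl-transitive}.

Fix $r$. Represent the $f$-preimages of the finitely many chambers of $X_\infty(c_\infty,2r)$ by sequences. For almost all $i$, this gives a $\delta$-preserving bijection from the chambers of $X_i(c_i,2r)$ onto those of $X_\infty(c_\infty,2r)$. Two chambers share their face of cotype $J$ exactly when their distance lies in $\langle J\rangle$. So this bijection is an isomorphism $f_i$ of simplicial complexes.

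The set $f_i\hat G_i[r]f_i^{-1}$ has finitely many possible values, so it equals a fixed set $\mathcal E$ for almost all $i$. An element of $\mathcal E$ is induced by some $g_i\in G_i(K_i)$ for almost all $i$, and hence by $\rho(g)$, where $g=(g_i)$. Conversely, every $\rho(g)$ that moves $c_\infty$ by at most $r$ induces an element of $\mathcal E$. By density, $\mathcal E=\hat G_\infty[r]$. Thus $(X_i,\hat G_i)$ is $r$-close to $(X_\infty,\hat G_\infty)$ for almost all $i$.
\end{proof}

\section{Arithmetic convergence}\label{Sec:arithmetic}

This section recasts the theory of close fields \cite{Del} in terms of $\U$. The quadratic case of Proposition~\ref{Prop:topology of L} is essentially contained in \cite{Stu}.

Let $(F_i)$ be a sequence of local fields with residue field $\F_q$. For $x\in\prod_\U F_i$, put $v(x)=\lim v_{F_i}(x_i)\in\Z\cup\{\pm\infty\}$. Let $F^\flat$ be the subring $\{v>-\infty\}$, and let $F_\infty$ be its quotient by the ideal $\{v=+\infty\}$. We write $x\mapsto x_\infty$ for the quotient map.

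\begin{lemma}\label{Lem:limit field}
The ring $F_\infty$ is a local field with valuation $v$ and residue field $\F_q$, and $\OO_{F_\infty}/\m_{F_\infty}^r=\prod_\U\OO_{F_i}/\m_{F_i}^r$ for all $r$. If the extensions $F_i'/F_i$ all have the same ramification index and the same residue degree, then $F'_\infty/F_\infty$ also has this ramification index and this residue degree.
\end{lemma}
\begin{proof}
If $v(x)$ is finite, then $x^{-1}\in F^\flat$. So $F_\infty$ is a discretely valued field, and its residue rings are as stated. Let $\pi_i$ be a uniformiser of $F_i$, and let $[\,\cdot\,]_i$ be the Teichm\"uller lift. Then $\pi=(\pi_i)_\infty$ is a uniformiser, and the elements $[a]=([a]_i)_\infty$ represent the residue field. Every series $\sum_{k\ge0}[a_k]\pi^k$ converges, namely to the class of $(\sum_k[a_k]_i\pi_i^k)_i$. Hence $F_\infty$ is complete. The last assertion is clear.
\end{proof}

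\begin{definition}\label{Def:pairs}
For $e\in\{1,2,3\}$, let $\LL_{q,e}$ be the set of isomorphism classes of pairs of local fields $K\subset L$, where $K$ has residue field $\F_q$ and $L/K$ is totally ramified of degree $e$. Two pairs are \emph{$r$-close} if some ring isomorphism $\OO_L/\m_L^{er}\to\OO_{L'}/\m_{L'}^{er}$ takes $\OO_K/\m_K^r$ onto $\OO_{K'}/\m_{K'}^r$. As in Definition~\ref{Def:actions}, this defines an ultrametric.
\end{definition}

If $L/K$ is inseparable, then $e=p$ and $L^p\subset K$. As $[L:L^p]=p$, we get $K=L^p$. So the only inseparable pair is $(\F_q(\!(t^p)\!),\F_q(\!(t)\!))$.

Let $d(L/K)=v_L(f'(\pi_L))\in\N\cup\{\infty\}$ be the exponent of the different, where $f$ is the Eisenstein polynomial of a uniformiser $\pi_L$. It is infinite exactly for the inseparable pair.

\begin{lemma}\label{Lem:limit pair}
Let $(K_i,L_i)$ be a sequence in $\LL_{q,e}$.
\begin{enumerate}
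\item We have $\lim(K_i,L_i)=(K_\infty,L_\infty)$ in $\LL_{q,e}$. Moreover, $\lim v_{K_i}(p)=v_{K_\infty}(p)$ and $\lim d(L_i/K_i)=d(L_\infty/K_\infty)$.
\end{enumerate}
Assume further that each $L_i/K_i$ is separable, with Galois closure $\tilde L_i$. Let $\Gamma\le\mathfrak S_e$ be the Galois group of almost all of these closures, so that $\Gamma$ acts on $\tilde L_\infty$.
\begin{enumerate}\setcounter{enumi}{1}
\item If $L_\infty/K_\infty$ is separable, then $\tilde L_\infty$ is its Galois closure, and the Galois group is $\Gamma$.
\item If $L_\infty/K_\infty$ is inseparable, then $\Gamma$ fixes $L_\infty$ pointwise.
\end{enumerate}
\end{lemma}
\begin{proof}
An ultraproduct of finite structures of bounded size is isomorphic to almost all of its factors. With Lemma~\ref{Lem:limit field}, this gives the convergence of the pairs. If $f_i$ is the Eisenstein polynomial of a uniformiser of $L_i$, then $f_\infty$ is the Eisenstein polynomial of a uniformiser of $L_\infty$. This gives the rest of (1).

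The roots of $f_\infty$ are the limits in $\tilde L_\infty$ of the roots of $f_i$. If they are distinct, $\Gamma$ permutes them faithfully. Since $[\tilde L_\infty:K_\infty]=|\Gamma|$ by Lemma~\ref{Lem:limit field}, (2) follows. Finally, a purely inseparable extension has only one $K_\infty$-embedding in $\tilde L_\infty$, which gives (3).
\end{proof}

\begin{proposition}\label{Prop:topology of L}
The space $\LL_{q,e}$ is compact and countable, and its isolated points are the pairs of characteristic $0$. If $e\ne p$, it is homeomorphic to $\hat\N$. If $e=p$, its second Cantor--Bendixson derivative consists of the inseparable pair alone.
\end{proposition}
\begin{proof}
By Lemma~\ref{Lem:limit pair}(1), the space is compact and the functions $v_K(p)$ and $d(L/K)$ are continuous. Only finitely many pairs have a given finite value of $v_K(p)$ \cite[Chapter~II, \S5, Proposition~14]{Lan}. So the pairs of characteristic $0$ are isolated, and there are countably many of them.

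Let $(K,L)$ have characteristic $p$. Let $K_i$ be obtained by adjoining $p^{1/i}$ to the unramified extension of $\mathbf Q_p$ with residue field $\F_q$. Then $K_\infty\cong\F_q(\!(t)\!)\cong K$. Lifting an Eisenstein polynomial of $L$ to $K^\flat$ gives extensions $L_i/K_i$ with limit $(K,L)$. So $(K,L)$ is not isolated.

If $e\ne p$, then $L$ is generated by an $e$-th root of a uniformiser of $K$. The only pair of characteristic $p$ is therefore $(\F_q(\!(t^e)\!),\F_q(\!(t)\!))$.

Suppose that $e=p$. The Eisenstein polynomials of degree $p$ over $\F_q(\!(t)\!)$ with a given finite $d$ form a compact set. By Krasner's lemma, they define finitely many extensions. So the separable pairs of characteristic $p$ are countable in number and isolated in the first derivative. The polynomials $x^p+t^jx+t$ have $d=pj$, so the corresponding pairs converge to the inseparable pair as $j\to\infty$.
\end{proof}

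\section{Convergence of residually split groups}\label{Sec:split}

\subsection{Construction of the Bruhat--Tits building}

We recall from \cite[4.1 and 4.2]{BT84} and \cite[1.15 and 3.1.1]{Tit79} the description of $G=G_{(\Delta,\id),K,L}$, for $L/K$ separable.

Let $\mathbf G$ be the pinned simply connected Chevalley group scheme of the given absolute type, with maximal torus $\mathbf T$ and a Chevalley--Steinberg system $(x_\alpha)$. Let $\tilde L$ be the Galois closure of $L/K$. Its Galois group $\Gamma\le\mathfrak S_e$ acts on the Dynkin diagram, and hence on $\mathbf G$ by pinned automorphisms. Then $G(K)$ is the group of fixed points of $\Gamma$ in $\mathbf G(\tilde L)$, where $\Gamma$ acts on $\mathbf G$ and on $\tilde L$ simultaneously. Let $M$ be the maximal torus of $G$ defined by $\mathbf T$. The maximal compact subgroup $M_0$ of $M(K)$ is $M(K)\cap\mathbf T(\OO_{\tilde L})$.

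Let $\Phi$ be the relative root system. To each non-divisible $a\in\Phi$ we attach an integer $e_a$ and a function $\nu_a\colon U_a(K)\to\Z\cup\{\infty\}$ on its root group.

\medskip\noindent\emph{The case $\Delta\ne\CBC_n$.} Here $\Phi$ is reduced. A root $a$ is the restriction of a $\Gamma$-orbit $O_a$ of absolute roots, and we set $e_a=|O_a|\in\{1,e\}$. If $e>1$, then $e_a=1$ exactly when $a$ is long. Let $L_a$ be $K$ if $e_a=1$, and $L$ otherwise. The $K$-embeddings $\iota_\alpha\colon L_a\to\tilde L$ are indexed $\Gamma$-equivariantly by $\alpha\in O_a$, with $\iota_{-\alpha}=\iota_\alpha$. The elements of $U_a(K)$ are
\[
x_a(u)=\prod_{\alpha\in O_a}x_\alpha(\iota_\alpha u)\quad(u\in L_a),\qquad\text{and}\quad\nu_a(x_a(u))=v_{L_a}(u).
\]
The group $M_0$ is the product, over the simple roots $a$, of the groups $a^\vee(\OO_{L_a}^\times)$, where $a^\vee(u)=\prod_{\alpha\in O_a}\alpha^\vee(\iota_\alpha u)$.

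\medskip\noindent\emph{The case $\Delta=\CBC_n$.} Here $G$ is the special unitary group of the form $\sum_{j=-n}^n\bar x_{-j}x_j$ over $L$, and $M$ is the diagonal torus. Let $E_{jk}$ denote the matrix units. The non-divisible roots are $\varepsilon_j$ and $\varepsilon_j-\varepsilon_k$, where $j,k\ne0$, $j\ne\pm k$ and $\varepsilon_{-j}=-\varepsilon_j$. The root groups are given by
\begin{align*}
a&=\varepsilon_j-\varepsilon_k:& x_a(u)&=1+uE_{jk}-\bar uE_{-k,-j},& \nu_a&=v_L(u),& e_a&=2;\\
a&=\varepsilon_j:& x_a(u,z)&=1-\bar uE_{j0}+uE_{0,-j}-zE_{j,-j},& \nu_a&=v_L(z),& e_a&=4.
\end{align*}
Here $u,z\in L$, and in the second line $z+\bar z=u\bar u$.

\medskip
In both cases, $\Sigma=\{e_aa\}$ is a reduced root system, and $W$ is its affine Weyl group. If $e>1$, the type of $\Sigma$ is the entry $\Delta^u$ of \eqref{Tab:ramified}. For $b=e_aa\in\Sigma$, we also write $U_b$, $x_b$, $\nu_b$ for $U_a$, $x_a$, $\nu_a$. The walls of the standard apartment $A$ are the hyperplanes $\{b=k\}$, with $b\in\Sigma$ and $k\in\Z$. We take $c=\{0<b<1\text{ for all }b\in\Sigma^+\}$ as base chamber. We use two facts.
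\begin{enumerate}
\item[(R1)] The function $\nu_b$ takes every integer value. The set of points of $A$ fixed by $x\in U_b(K)\setminus\{1\}$ is $\{b+\nu_b(x)\ge0\}$.
\item[(R2)] The stabiliser $B$ of $c$ is the product, in a fixed order, of $M_0$, of the groups $\{\nu_b\ge0\}$ for $b>0$, and of the groups $\{\nu_b\ge1\}$ for $b<0$.
\end{enumerate}

\subsection{Bounded elements}

For the rest of this section, $(K_i,L_i)$ is a sequence of separable pairs in $\LL_{q,e}$, and $G_i=G_{(\Delta,\id),K_i,L_i}$. We may assume that $\Gamma$, its action on $\mathbf G$ and the indexing of the embeddings do not depend on $i$. Put $B^\flat=\prod_\U B_i$ and $M_0^\flat=\prod_\U M_{0,i}$. Let $U_b^\flat$ be the subgroup of $\prod_\U U_b(K_i)$ on which $\nu_b(x)=\lim\nu_b(x_i)$ is not $-\infty$. By (R1), it is contained in $G^\flat$.

\begin{lemma}\label{Lem:generators}
\begin{enumerate}
\item The group $G^\flat$ is generated by $M_0^\flat$ and the groups $U_b^\flat$. If $\Delta\ne\CBC_n$, it is generated by the groups $U_{\pm b}^\flat$ with $b$ simple.
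\item Let $G_\infty$ be a residually split group over $K_\infty$ with the same system $\Sigma$, and let $\rho\colon G^\flat\to G_\infty(K_\infty)$ be a homomorphism. Suppose that $\rho(M_0^\flat)\subset M_{0,\infty}$, and that for each $b\in\Sigma$ the map $\rho$ sends $U_b^\flat$ into $U_b(K_\infty)$ and preserves $\nu_b$. Then $\rho$ is a reduction.
\end{enumerate}
\end{lemma}
\begin{proof}
For $s\in S$, let $b_s\in\Sigma$ and $k_s\in\Z$ be such that $b_s+k_s$ is negative on $c$ and vanishes on its panel of type $s$. By (R1), an element of $U_{b_s}$ with $\nu_{b_s}=k_s$ fixes this panel but not $c$. So it lies in $BsB$. Choose $y_s\in U_{b_s}^\flat$ with $\nu_{b_s}(y_s)=k_s$. If $g\in G^\flat$ and $s_1\cdots s_n$ is a reduced word for $w(g)$, then
\[
g\in B^\flat y_{s_1}B^\flat\cdots y_{s_n}B^\flat.
\]
Together with (R2), this gives the first assertion of (1).

Under the hypotheses of (2), we have $\rho(B^\flat)\subset B_\infty$ by (R2), and $\rho(y_s)\in B_\infty sB_\infty$ by (R1). So the displayed formula shows that $w(\rho(g))=w(g)$.

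Finally, let $\Delta\ne\CBC_n$ and let $a$ be simple. With the usual sign convention, put $n_a(u)=x_a(u)x_{-a}(u^{-1})x_a(u)$. Then $a^\vee(u)=n_a(u)n_a(1)^{-1}$. Moreover, conjugation by $n_a(1)$ permutes the groups $U_b^\flat$ as the reflection in $a$ permutes $\Sigma$. The second assertion of (1) follows.
\end{proof}

\subsection{Construction of the reduction}

Let $G_\infty=G_{(\Delta,\id),K_\infty,L_\infty}$. By \eqref{Eq:inseparable}, this is the split group with root system $\Sigma$ if $L_\infty/K_\infty$ is inseparable. For $\Delta\ne\CBC_n$, $b=e_aa$ and $u\in L_a^\flat$, we put
\[
\kappa_b(u)=\begin{cases}u_\infty\in L_{a,\infty}&\text{if $L_\infty/K_\infty$ is separable,}\\ u_\infty^{e_a}\in K_\infty&\text{if $L_\infty/K_\infty$ is inseparable.}\end{cases}
\]
The second line makes sense because $K_\infty=L_\infty^p$ and $e_a\in\{1,p\}$. In both cases $\kappa_b$ is a ring homomorphism that preserves the normalised valuations.

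\begin{proposition}\label{Prop:residually split}
There is a reduction $\rho\colon G^\flat\to G_\infty(K_\infty)$. If $\Delta\ne\CBC_n$, it satisfies
\begin{equation}\label{Eq:rho on roots}
\rho(x_b(u))=x_b(\kappa_b(u))\qquad(b\in\Sigma),
\end{equation}
for a suitable choice of signs in the parametrisations of the root groups of $G_\infty$.
\end{proposition}
\begin{proof}
The generators in Lemma~\ref{Lem:generators}(1) lie in $\mathbf G(\tilde L^\flat)$. For $x_a(u,z)$, this holds because $z+\bar z=u\bar u$ implies $2v_L(u)\ge v_L(z)$. So $G^\flat\subset\mathbf G(\tilde L^\flat)$, and the ring homomorphism $\tilde L^\flat\to\tilde L_\infty$ induces a homomorphism
\[
\rho_0\colon G^\flat\to\mathbf G(\tilde L_\infty).
\]
In each of the following cases, we check the hypotheses of Lemma~\ref{Lem:generators}(2).

\medskip\noindent\emph{Case 1: $L_\infty/K_\infty$ is separable.} By Lemma~\ref{Lem:limit pair}(2), the group of fixed points of $\Gamma$ in $\mathbf G(\tilde L_\infty)$ is $G_\infty(K_\infty)$. It contains the image of $\rho_0$. We have $\rho_0(x_a(u))=x_a(u_\infty)$ and $\rho_0(x_a(u,z))=x_a(u_\infty,z_\infty)$. Also $\rho_0(M_0^\flat)\subset\mathbf T(\OO_{\tilde L_\infty})$. So we can take $\rho=\rho_0$.

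\medskip\noindent\emph{Case 2: $L_\infty/K_\infty$ is inseparable and $\Delta\ne\CBC_n$.} Then $p=e$. Let $\mathbf H$ be the reduced subgroup of $\mathbf G_{\F_p}$ fixed by the pinned action of $\Gamma$. It is a split semisimple group with root system $\Phi$. Its root groups and coroots are
\[
y_a(u)=\prod_{\alpha\in O_a}x_\alpha(u),\qquad h_a(u)=\prod_{\alpha\in O_a}\alpha^\vee(u);
\]
see \cite[\S8]{Ste68}. It is simply connected, because the $h_a$ with $a$ simple form a basis of the $\Gamma$-fixed cocharacters of $\mathbf T$. By Lemma~\ref{Lem:limit pair}(3), all the embeddings $\iota_\alpha$ have the same limit. Hence
\[
\rho_0(x_a(u))=y_a(u_\infty),\qquad\rho_0(a^\vee(u))=h_a(u_\infty).
\]
In particular $\rho_0(G^\flat)\subset\mathbf H(L_\infty)$.

The ratio of the squared root lengths in $\Phi$ is $p$, and $\Sigma$ is obtained from $\Phi$ by multiplying the short roots by $p$. Let $\mathbf H'$ be the split simply connected $\F_p$-group with root system $\Sigma$. The very special isogeny $\beta\colon\mathbf H\to\mathbf H'$ (see \cite[Proposition~7.1.5]{CGP} or \cite[Theorem~28]{Ste67}) satisfies
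\[
\beta(y_a(u))=x_b(\pm u^{e_a}),\qquad\beta(h_a(u))=b^\vee(u^{e_a})\qquad(b=e_aa).
\]
We absorb the signs into the $x_b$, and put $\rho=\beta\circ\rho_0$. Then \eqref{Eq:rho on roots} holds. So $\rho$ takes its values in $\mathbf H'(K_\infty)=G_\infty(K_\infty)$ and preserves each $\nu_b$. It maps $M_0^\flat$ into $M_{0,\infty}$, by the formula for the coroots.

\medskip\noindent\emph{Case 3: $L_\infty/K_\infty$ is inseparable and $\Delta=\CBC_n$.} Then $L_\infty$ has characteristic $2$, and $\bar u_\infty=u_\infty$ for all $u\in L^\flat$. For $x_a(u,z)\in U_a^\flat$, the relation $z+\bar z=u\bar u$ becomes $0=u_\infty^2$. So $u_\infty=0$, and
\[
\rho_0(x_{\varepsilon_j}(u,z))=1+z_\infty E_{j,-j},\qquad\rho_0(x_{\varepsilon_j-\varepsilon_k}(u))=1+u_\infty(E_{jk}+E_{-k,-j}).
\]
An element of $M_0^\flat$ is a diagonal matrix with unit entries $t_j$, where $t_{-j}=\bar t_j^{-1}$ and $t_0=\prod_{j>0}\bar t_j/t_j$. In the limit, $t_{-j}=t_j^{-1}$ and $t_0=1$.

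These matrices are the standard root elements and torus elements of $\Sp_{2n}(L_\infty)$, acting on the coordinates of non-zero index. The root system of this group is $\{2\varepsilon_j,\varepsilon_j-\varepsilon_k\}=\frac12\Sigma$, and the functions $\nu_b$ are preserved. Squaring is an isomorphism of valued fields $L_\infty\to K_\infty$. So composing $\rho_0$ with it gives a reduction to $\Sp_{2n}(K_\infty)=G_\infty(K_\infty)$.
\end{proof}

\section{Convergence of arbitrary groups}\label{Sec:descent}

\begin{theorem}\label{Thm:limit}
Let $\Lambda=(\Delta,\theta)$ be a local index, and let $(K_i,L_i)$ be separable pairs in $\LL_{q,e(\Delta)}$. Put $G_i=G_{\Lambda,K_i,L_i}$ for $i\in\N\cup\{\infty\}$. Then $\lim\,(X_{G_i},\hat G_i)=(X_{G_\infty},\hat G_\infty)$.
\end{theorem}
\begin{proof}
By Proposition~\ref{Prop:criterion}, it suffices to construct a reduction. By Proposition~\ref{Prop:residually split}, we may assume that $\theta\ne\id$. Then $e\le2$ and $\Delta\ne\CBC_n$.

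Let $k$ be the order of $\theta$. For $i\in\N$, let $K_i'/K_i$ be unramified of degree $k$, and put $L_i'=L_iK_i'$. Let $\Fr$ be the Frobenius automorphism of $L_i'/L_i$. By Lemma~\ref{Lem:limit field}, $K'_\infty/K_\infty$ is unramified of degree $k$ and $L'_\infty=L_\infty K'_\infty$. The limit of the automorphisms $\Fr$ is the Frobenius of $L'_\infty/L_\infty$.

For $i\in\N\cup\{\infty\}$, let $G_i'=G_{(\Delta,\id),K_i',L_i'}$. It is the base change of the $K_i$-group $G_{(\Delta,\id),K_i,L_i}$. We also write $\Fr$ for the resulting semilinear automorphism of $G'_i$. It fixes the base chamber and maps $x_b(u)$ to $x_b(\Fr\,u)$. Let $\rho\colon G'^\flat\to G'_\infty(K'_\infty)$ be the reduction given by Proposition~\ref{Prop:residually split}.

For $i\in\N$, Theorem~\ref{Thm:classification} gives an isomorphism $(G_i)_{K_i'}\cong G_i'$. The $K_i$-structure of $G_i$ then defines a second semilinear automorphism $\phi_i$ of $G'_i$. It satisfies $\phi_i^k=1$, and its fixed points in $G_i'(K_i')$ form the group $G_i(K_i)$. By Proposition~\ref{Prop:descent facts} and chamber-transitivity, we can choose the isomorphism so that $\phi_i$ fixes the base chamber. After replacing $\theta$ by a conjugate, $\phi_i$ acts on $(W',S')$ by $\theta$ for almost all $i$. Let $\phi$ be the automorphism $(\phi_i)$ of $G'^\flat$.

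Let $M_{\mathrm{ad}}$ be the image of the torus $M$ in the adjoint group of $G_i'$. An element $t\in M_{\mathrm{ad}}(K'_i)$ maps $x_{\pm b}(u)$ to $x_{\pm b}(t_b^{\pm1}u)$ for some $t_b\in(L'_a)^\times$, where $b=e_aa$. The scalars $t_b$ with $b$ simple can be prescribed arbitrarily, and they determine $t$.

\begin{claim}\label{Claim:decomposition}
For almost all $i$, we have $\phi_i=\Int(g_i)\circ\Int(t_i)\circ\tau\circ\Fr$, where $g=(g_i)\in G'^\flat$, the elements $t_i\in M_{\mathrm{ad}}(K_i')$ have scalars $(t_i)_b$ of bounded valuation, and $\tau$ is a pinned automorphism of $\mathbf G$. If $e=2$, then $\tau$ is trivial.
\end{claim}
\begin{claimproof}
The map $\phi_i\circ\Fr^{-1}$ is a $K_i'$-automorphism of $G'_i$. It is therefore the product of a $K'_i$-point of the adjoint group and a pinned automorphism $\tau$ commuting with $\Gamma$. The latter is the same for almost all $i$. If $e=2$, then $\tau\in\Gamma$. A non-trivial $\tau$ would twist the $*$-action by the unramified quadratic character, and the extension attached to $G_i$ would not be $L_i$. So $\tau=1$ in that case.

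By the Bruhat decomposition, the point of the adjoint group can be written as $\Int(g_i)\Int(t_i)$, with $g_i\in G_i'(K_i')$ and $t_i\in M_{\mathrm{ad}}(K_i')$. The element $t_i$ acts on $A$ by a translation in the coweight lattice of $\Sigma$. Up to sign, the coordinates of this translation are the valuations of the $(t_i)_b$. The group $M(K_i')$ realises the coroot lattice, which has finite index. After moving an element of $M(K_i')$ from $t_i$ to $g_i$, we may thus assume that the translation lies in a fixed finite set. Since $\phi_i$, $\tau$ and $\Fr$ fix the base chamber, $g_i$ then moves it by a bounded distance.
\end{claimproof}

Let $t_\infty$ be the point of the adjoint torus of $G'_\infty$ with $(t_\infty)_b=\kappa_b\big(((t_i)_b)_i\big)$ for all simple $b$. We define a semilinear automorphism of $G'_\infty$ by
\[
\phi_\infty=\Int(\rho(g))\circ\Int(t_\infty)\circ\tau\circ\Fr.
\]

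\begin{claim}\label{Claim:equivariance}
We have $\rho\circ\phi=\phi_\infty\circ\rho$ and $\phi_\infty^k=1$. Moreover, $w'(\phi_\infty(h))=\theta(w'(h))$ for all $h\in G'_\infty(K'_\infty)$.
\end{claim}
\begin{claimproof}
Each of the four factors of $\phi$ moves the base chamber by a bounded distance, so it preserves $G'^\flat$. We show that $\rho$ intertwines it with the corresponding factor of $\phi_\infty$. This is clear for $\Int(g)$. For the other three, Lemma~\ref{Lem:generators}(1) allows us to check it on the elements $x_{\pm b}(u)$ with $b$ simple. There it follows from \eqref{Eq:rho on roots}. Indeed, $\kappa_b$ is multiplicative and commutes with $\Fr$. And if $\tau\ne1$, then $e=1$, $\rho=\rho_0$, and $\tau$ simply permutes the $x_{\pm b}$.

It follows that the identities $\phi_\infty^k(h)=h$ and $w'(\phi_\infty(h))=\theta(w'(h))$ hold for $h$ in the image of $\rho$. This image is dense by Proposition~\ref{Prop:criterion}. As $\phi_\infty$ is continuous and $w'$ is locally constant, they hold on all of $G'_\infty(K'_\infty)$. Finally, $\phi_\infty^k$ is an algebraic automorphism and the rational points are Zariski dense, so $\phi_\infty^k=1$.
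\end{claimproof}

By Galois descent, $\phi_\infty$ defines a $K_\infty$-form $G''$ of $G'_\infty$. By Claim~\ref{Claim:equivariance}, $\phi_\infty$ fixes the base chamber and acts on $S'$ by $\theta$. We now read off the invariants of $G''$.
\begin{itemize}
\item If $e=1$, its local index is $(\Delta,\theta)$.
\item If $e=2$ and $L_\infty/K_\infty$ is separable, its local index is again $(\Delta,\theta)$. Since $\tau=1$, it is an inner form of $G_{(\Delta,\id),K_\infty,L_\infty}$. So the extension attached to it is $L_\infty$.
\item If $L_\infty/K_\infty$ is inseparable, then $G'_\infty$ is split with diagram $\Delta^u$. So the local index of $G''$ is $(\Delta^u,\theta)$.
\end{itemize}
In each case $G''\cong G_\infty$, by Theorem~\ref{Thm:classification} and \eqref{Eq:inseparable}.

By Proposition~\ref{Prop:descent facts}, all the $G_i$ with $i\in\N\cup\{\infty\}$ have the same $(W,S)$ and the same numbers $q_s$. For each of them, $w$ is the restriction of $w'$. Hence $G^\flat$ is contained in the group of fixed points of $\phi$ in $G'^\flat$. By Claim~\ref{Claim:equivariance}, $\rho$ maps it into $G_\infty(K_\infty)$, and this restriction of $\rho$ is a reduction.
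\end{proof}

\section{Continuity from pairs of fields to groups acting on buildings}\label{Sec:proofs}

Let $\Psi_{\Lambda,q}\colon\LL_{q,e(\Delta)}\to\Palg$ be the restriction of $\Psi$ to the summand indexed by $(\Lambda,q)$.

\begin{proposition}\label{Prop:embedding}
Each $\Psi_{\Lambda,q}$ is a homeomorphism onto a compact subset of $\PP$. If $(K,L)$ and $(K',L')$ are separable, then $\hat G_{\Lambda,K,L}$ and $\hat G_{\Lambda',K',L'}$ are isomorphic as abstract groups only if $\Lambda=\Lambda'$ and $(K,L)\cong(K',L')$.
\end{proposition}
\begin{proof}
We begin with the second assertion. By \cite[Th\'eor\`eme~8.11 and Corollaire~8.13]{BoT}, an abstract isomorphism between the two groups comes from an isomorphism of fields $K\to K'$ and an isomorphism of algebraic groups over it. (Non-central isogenies do not intervene, since a local field of positive characteristic is imperfect.) An isomorphism between local fields preserves the valuations, so it preserves the invariants of Theorem~\ref{Thm:classification}. This proves the second assertion. It follows that $\Psi_{\Lambda,q}$ is injective, because the inseparable pair is sent to a group of index $\Lambda^u\ne\Lambda$.

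Let $(K_i,L_i)$ converge to $(K,L)$, and let $\U$ be any non-principal ultrafilter. By Lemma~\ref{Lem:limit pair}(1), $(K_\infty,L_\infty)\cong(K,L)$. If almost all terms are separable, Theorem~\ref{Thm:limit} gives $\lim\Psi_{\Lambda,q}(K_i,L_i)=\Psi_{\Lambda,q}(K,L)$. Otherwise almost all terms are equal to the inseparable pair, and the same conclusion is trivial. As $\U$ is arbitrary, $\Psi_{\Lambda,q}$ is continuous. Its source is compact by Proposition~\ref{Prop:topology of L}, so it is a homeomorphism onto its image.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{Thm:all ranks} and~\ref{Thm:explicit all ranks}]
The map $\Psi$ is surjective by Theorem~\ref{Thm:classification}. By Proposition~\ref{Prop:descent facts}, the valency is constant on the image of $\Psi_{\Lambda,q}$, and it equals
\[
\sum_Jq^{\ell'(w_J)}\ge\sum_Jq^{|J|},
\]
where $J$ runs over the orbits of $\theta$. A bound on the valency therefore bounds both $q$ and the number of vertices of $\Delta$, and leaves finitely many pairs $(\Lambda,q)$. So Theorem~\ref{Thm:all ranks} follows from Proposition~\ref{Prop:embedding} and the fact that the valency is locally constant.

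For the same reason, the images of the $\Psi_{\Lambda,q}$ form a locally finite cover of $\Palg$ by compact sets. Hence $\Psi$ is closed, and each Cantor--Bendixson derivative of $\Palg$ is the union of the corresponding derivatives of these images. The fibres of $\Psi$ are given by Proposition~\ref{Prop:embedding}, and the derivatives by Proposition~\ref{Prop:topology of L}. In particular, the second derivative is the set of images of inseparable pairs, which is discrete. These images are the groups of index $\Lambda^u$ over $\F_q(\!(t)\!)$ with $p=e(\Delta)$. By \eqref{Tab:ramified}, they are exactly the groups listed in Theorem~\ref{Thm:explicit all ranks}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{Thm:main} and~\ref{Thm:explicit trees}]
Let $\Palg_T$ be the set of elements of $\Palg$ whose building is isomorphic to $T$. By \eqref{Tab:rank one}, it is a finite union of images of maps $\Psi_{\Lambda,q}$, so it is compact. The natural map $\Palg_T\to\ST$ has image $\Salg$, and it is injective by Proposition~\ref{Prop:embedding}.

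To see that it is continuous, let $(T,H_i)$ converge to $(T,H)$ in $\PP$. For $r\ge1$, an isomorphism between balls $T(c,2r)$ that matches their central edges extends to an automorphism of the semiregular tree $T$. After conjugating $H_i$, we may therefore assume that $H_i[r_i]=H[r_i]$, with $r_i\to\infty$. Then every element of $H$ is a limit of elements of the $H_i$. Conversely, a limit of elements of the $H_i$ along a subsequence agrees with an element of $H$ on every ball, so it lies in $H$. This means that $H_i\to H$ in $\Sub(\Aut(T))$ \cite[Lemma~2.1]{CR}.

Since $\ST$ is Hausdorff, $\Salg$ is closed in $\ST$ and homeomorphic to $\Palg_T$. This proves Theorem~\ref{Thm:main}.

By \eqref{Tab:rank one}, $\Palg_T$ is empty unless $T$ has bidegree $(p^m+1,p^n+1)$ with $m/n\in\{1,2,\frac32,3,4,\frac43\}$. We count the pairs $(\Lambda,q)$ giving such a tree.
\begin{itemize}
\item Let $m=n$. The first line of \eqref{Tab:rank one} contributes $\sum_{d\mid n}|(\Z/d\Z)^\times/\pm1|$ pairs. This is the number of orbits of $\pm1$ on $\Z/n\Z$, namely $\lfloor n/2\rfloor+1$. The diagram $\CBC_1$ contributes one more pair. The reflection of $A_3$ contributes another one if $3\mid n$.
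\item If $m/n\in\{2,\frac32\}$, there are two pairs.
\item If $m/n\in\{3,4,\frac43\}$, there is one pair.
\end{itemize}
In each of the first two cases, exactly one pair has $e=2$. All other pairs have $e=1$.

If $p$ is odd, or if we are in the third case, then always $e\ne p$. So each $(\Lambda,q)$ contributes a separate copy of $\hat\N$. If $p=2$ in one of the first two cases, then $\Palg_T$ is a countable compact metric space whose second derivative is a single point. The same holds for $\hat\N^2$, so the two spaces are homeomorphic \cite[Th\'eor\`eme~1]{MS}. The description of the isolated points follows from Proposition~\ref{Prop:topology of L}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:rigidity}]
Put $X=X_G$. In dimension at least $2$, the building determines the pair $(X,\hat G)$, since $\hat G$ is generated by the root groups of the spherical building at infinity (see \cite{Wei}).

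Suppose that $K$ has positive characteristic. By Theorem~\ref{Thm:explicit all ranks}, $(X,\hat G)$ is a limit of other elements $(X_i,\hat G_i)$ of $\Palg$. No $X_i$ is isomorphic to $X$. But for each $R$ and all large $i$, chamber-transitivity shows that every ball of radius $R$ in $X_i$ is isomorphic to a ball of $X$. So $X$ is not locally rigid.

Suppose now that $K$ has characteristic $0$ and that $\dim X\ge3$. Let $(m_{st})$ be the Coxeter matrix of $X$.

\begin{claim*}
A simply connected complex $Y$ whose balls of radius $3$ are isomorphic to balls of $X$ is the Bruhat--Tits building of an algebraic group.
\end{claim*}
\begin{claimproof}
Let $\sigma$ be a non-empty simplex. Call an $S$-colouring of the vertices of its star \emph{good} if every chamber containing $\sigma$ receives all the colours, and its face of cotype $\{s,t\}$ has a generalised $m_{st}$-gon as link, for all $s\ne t$. Stars in $X$ are gallery-connected. So the good colourings in $X$ are the restrictions of the type function composed with a symmetry of $(m_{st})$. In particular, for $\sigma\subset\sigma'$, restriction is a bijection between the good colourings at $\sigma$ and those at $\sigma'$. This can be checked in balls of radius $3$, so it also holds in $Y$. The good colourings thus form a covering space of $Y$, which is trivial.

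Consequently, $Y$ is the realisation of a chamber system of type $(m_{st})$ whose proper residues are spherical buildings. As $\dim Y\ge3$, all residues of rank $3$ are proper. By Tits' local criterion (\cite{Tit81}, see also \cite[Chapter~4]{Ron}), the universal $2$-cover of $Y$ is a building. This $2$-cover is an isomorphism on each proper residue, since buildings are simply $2$-connected. Hence it is a topological covering, and so an isomorphism. Finally, every thick locally finite irreducible affine building of dimension at least $3$ is the building of an algebraic group, by Tits' classification (\cite{Tit86}, see also \cite[Chapter~28]{Wei}).
\end{claimproof}

If $X$ were not locally rigid, the claim would give, for each $R\ge3$, an element $(Y_R,H_R)\in\Palg$ such that $Y_R\not\cong X$ and all balls of radius $R$ in $Y_R$ occur in $X$. These elements have the same valency as $X$. By Theorem~\ref{Thm:all ranks}, a subsequence converges to some $(Y,H)\in\Palg$. Every ball of $Y$ occurs in $X$, and $X$ has finitely many orbits of vertices, so $Y\cong X$ by K\H onig's lemma. Hence $(Y,H)=(X,\hat G)$. This point is isolated by Theorem~\ref{Thm:explicit all ranks}, which contradicts $Y_R\not\cong X$.
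\end{proof}

\end{document}
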